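\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{induction}{Induction hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\eps{\varepsilon}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cW{\mathcal W}
\newcommand\x{\boldsymbol x}
\newcommand\y{\boldsymbol y}
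\newcommand\z{\boldsymbol z}
\newcommand\ba{\boldsymbol a}
\newcommand\bb{\boldsymbol b}
\newcommand\bu{\boldsymbol u}
\newcommand\bw{\boldsymbol w}
\newcommand\La{\mathbf\Lambda}
\newcommand\bC{\mathbf C}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Multi-particle localization with long range interactions]
{Localization in the symmetrized distance for the multi-particle Anderson model with long range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove localization in the symmetrized distance for the multi-particle Anderson model with a H\"older continuous single-site distribution and an interaction whose gradient decays like an arbitrary inverse power, such as the Coulomb interaction. When the power exceeds an explicit threshold, and in particular for finite range interactions, the eigenfunction correlators decay exponentially in this distance.
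\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A fixed number of particles in a strong random lattice potential remains localized when a finite range interaction is switched on. This was shown by Chulaevsky and Suhov \cite{CS1,CS2} with a multiscale analysis, and by Aizenman and Warzel \cite{AW} with fractional moments. Klein and Nguyen \cite{KN} adapted the bootstrap multiscale analysis of \cite{GK1} to this model and reached probability bounds $e^{-L^\zeta}$ for every $\zeta<1$. In \cite{AW,KN} decay is measured in the Hausdorff distance $d_H$ between the sets of occupied sites. For three or more particles, $d_H$ does not see the transfer of a particle between two occupied regions: it vanishes between $(x,x,y)$ and $(x,y,y)$. Aizenman and Warzel expected exponential decay in the symmetrized distance $d_S\ge d_H$, and left this open.

Later work gave partial answers and allowed some interactions of infinite range. Chulaevsky and Suhov \cite{CS3} obtained stretched exponential decay of correlators in $d_S$, for stretched exponentially decaying interactions and for densities that are smooth and bounded below on an interval; see also \cite{C1,BM}. In the continuum, Fauser and Warzel \cite{FW} proved exponential decay in $d_H$ for exponentially decaying interactions (see \cite{C2} for two particles on the lattice). For $N$ particles in $\R^d$ with an interaction of size $r^{-p}$, $p>48Nd-8d$, they proved stretched exponential decay in $d_H$.

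In this article we prove exponential decay in $d_S$ for all H\"older continuous distributions with a finite moment of some positive order. The interaction may have finite range or sufficiently fast polynomial decay. We also prove Anderson and dynamical localization for \emph{every} polynomial rate of decay of the interaction. To our knowledge, localization with the Coulomb interaction was not known even for two particles.

\begin{definition}\label{defmodel}
Fix $d,N\in\N$. For $1\le n\le N$, the $n$-particle Anderson model is the operator
\[
H^{(n)}=-\Delta^{(n)}+V^{(n)}_\omega+U^{(n)}\quad\text{on }\ell^2(\Z^{nd}),
\]
with the following ingredients. We write $\norm{\cdot}$ for the maximum norm and $\x_S=(x_i)_{i\in S}$.
\begin{enumerate}[(i)]
\item $\Delta^{(n)}$ is the adjacency operator of $\Z^{nd}$. (A diagonal term would only shift the energy.)
\item $V^{(n)}_\omega(\x)=\sum_{i=1}^n\omega_{x_i}$, where $\{\omega_u\}_{u\in\Z^d}$ are independent with a common law $\mu$. For some $\alpha\in(0,1]$ and $\kappa,\tau>0$ we have $\mu(I)\le\kappa\abs I^\alpha$ for all intervals $I$, and $\int\abs t^\tau d\mu(t)<\infty$.
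\item $U^{(n)}$ is a real function, invariant under permutations and under simultaneous translations of the particles, and $U^{(1)}=0$. There are $A,\beta>0$ such that for every nonempty $S\subsetneq\{1,\dots,n\}$ the cross term
$U_S(\x)=U^{(n)}(\x)-U^{(\abs S)}(\x_S)-U^{(n-\abs S)}(\x_{S^c})$ satisfies
\begin{equation}\label{cross}
\abs{U_S(\x)-U_S(\x')}\le A\Bigl(1+\min_{i\in S,\,j\notin S}\norm{x_i-x_j}\Bigr)^{-\beta}
\end{equation}
whenever $\x$ and $\x'$ are nearest neighbors.
\end{enumerate}
\end{definition}

A pair interaction $\sum_{i<j}\widetilde U(x_i-x_j)$ with $\widetilde U$ even satisfies \eqref{cross} if $\widetilde U(y)$, or only its discrete gradient, is $O(\norm y^{-\beta})$. The Coulomb potential $(1+\abs y)^{-1}$ has $\beta=2$, and $\log(1+\abs y)$ has $\beta=1$. Finite range interactions, including many-body ones, satisfy \eqref{cross} for every $\beta$.

Our notation is as follows.
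\begin{enumerate}[(i)]
\item For $\x,\y\in\R^{nd}$ we put $d_S(\x,\y)=\min_\pi\norm{\x-\pi\y}$, where $\pi$ runs over the permutations of the particles, and $\diam\x=\max_{i,j}\norm{x_i-x_j}$.
\item A \emph{rectangle} is a set $\Omega=\prod_{j=1}^n\Omega_j$, where each $\Omega_j\subset\Z^d$ is a product of $d$ nonempty finite intervals. The \emph{box} of side $L$ and center $\ba\in\R^{nd}$ is $\La^{(n)}_L(\ba)=\{\x\in\Z^{nd}:\norm{\x-\ba}\le L/2\}$.
\item $H_\Omega$ is the compression of $H^{(n)}$ to $\ell^2(\Omega)$. Its resolvent $G_\Omega(E)=(H_\Omega-E)^{-1}$ has kernel $G_\Omega(E;\x,\y)$.
\end{enumerate}

We use two of the notions of good box from \cite{KN}.

\begin{definition}
Let $\La$ be a box of side $L$ and $E\notin\sigma(H_\La)$. The box is \emph{$(\theta,E)$-suitable}, respectively \emph{$(m,E)$-regular}, if
\[
\abs{G_\La(E;\x,\y)}\le L^{-\theta},\quad\text{respectively}\quad\abs{G_\La(E;\x,\y)}\le e^{-m\norm{\x-\y}},
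\]
for all $\x,\y\in\La$ with $\norm{\x-\y}\ge L/100$. In all other cases, including $E\in\sigma(H_\La)$, it is \emph{nonsuitable}, respectively \emph{nonregular}.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
There are $\theta=\theta(d,N,\alpha,\tau,\beta)$, $\kappa_0=\kappa_0(d,N,\alpha,\beta,A)>0$ and $A_0=A_0(d,N,\beta,\mu)>0$ with the following property. Assume one of these three conditions.
\begin{enumerate}[\rm(a)]
\item \emph{(Finite volume criterion)} For $n=1,\dots,N$,
\begin{equation}\label{crit}
\liminf_{L\to\infty,\ L\in\N}\ L^\theta\sup_{E\in\R,\ \ba\in\R^{nd}}\P\bigl\{\La^{(n)}_L(\ba)\text{ is }(\theta,E)\text{-nonsuitable}\bigr\}=0 .
\end{equation}
\item \emph{(High disorder)} $\kappa\le\kappa_0$.
\item \emph{(Weak interaction)} \eqref{crit} holds for $n=1$, and $A\le A_0$.
\end{enumerate}
Then there are $m>0$, $\zeta\in(0,1]$ and $L_*$ such that for $n\le N$ and $L\ge L_*$:
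\begin{enumerate}[\rm(i)]
\item For all $E\in\R$ and $\ba\in\R^{nd}$,
\[
\P\bigl\{\La^{(n)}_L(\ba)\text{ is }(m,E)\text{-nonregular}\bigr\}\le e^{-mL^\zeta}.
\]
\item For all $\ba,\bb\in\R^{nd}$ with $d_S(\ba,\bb)>L$,
\[
\P\bigl\{\exists E\in\R:\ \La^{(n)}_L(\ba)\text{ and }\La^{(n)}_L(\bb)\text{ are }(m,E)\text{-nonregular}\bigr\}\le e^{-mL^\zeta}.
\]
\end{enumerate}
Moreover, we can take $\zeta=1$ if
\begin{equation}\label{beta0}
\beta>1+3(N-1)d/\alpha .
\end{equation}
\end{theorem}

\begin{remark}
The main theorem of \cite{KN} concerns finite range pair interactions and bounded, compactly supported densities. Under a condition at one scale, it gives (i) for every $\zeta<1$, with $m$ depending on $\zeta$. It also gives (ii) for every $\zeta<1$, with $d_H$ in place of $d_S$ and $E$ in a short interval. Its conclusion (i) implies \eqref{crit}. So whenever that theorem applies, Theorem~\ref{main} holds with $\zeta=1$.

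Since (i) implies \eqref{crit}, condition (a) is also necessary. Replacing $\omega$ by $\lambda\omega$ replaces $\kappa$ by $\kappa\lambda^{-\alpha}$, so (b) holds for large $\lambda$. In (ii), $d_S(\ba,\bb)$ cannot be replaced by $\norm{\ba-\bb}$, because for $\bb=\pi\ba$ the two boxes have the same spectrum.
\end{remark}

\begin{remark}
When \eqref{beta0} fails, as it does for the Coulomb interaction, we obtain a fixed mass $m$ but only some small $\zeta>0$. We do not know whether $\zeta=1$ is possible for all $\beta>0$. We suspect not, since particles trapped in a region of nearly constant potential may act as a heat bath for the others, but we have no proof. All constants depend on $N$.
\end{remark}

Theorem~\ref{main} is proved in Section~\ref{secmsa}, using two new ingredients. The first is a Wegner estimate between any two rectangles that are disjoint up to permutations (Theorem~\ref{wegner}(ii)). The idea of varying the potential on a set that the two rectangles occupy with different numbers of particles comes from Chulaevsky's work (see \cite{CS3}), where it requires regularity of the conditional law of a sample mean. We need no such assumption.

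The second is the form of the induction. As in \cite{CS2,AW}, a spread out configuration is split into two clusters. Their interaction is far too large to be treated as a perturbation on the scale of the box, so we keep it. One cluster stays mobile, and the other becomes a finite dimensional internal degree of freedom of the first, whose particles we call spectators. The influence of the spectators is estimated perturbatively only on a scale logarithmic in their volume. Larger scales are reached by a multiscale analysis in the mobile variables alone.

Theorem~\ref{main} has the following consequences, proved in Section~\ref{secloc}. If $H$ has pure point spectrum, with eigenprojections $P_E$, we put
\[
Q(\x,\y)=\sum_E\norm{P_E\delta_{\x}}\,\norm{P_E\delta_{\y}}\le1 .
\]
We write $\langle\x\rangle=(1+\norm\x^2)^{1/2}$, and $T_{\x}$ for multiplication by $\langle\,\cdot-\x\rangle^{Nd}$.

\begin{corollary}\label{cor}
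Under the conclusions of Theorem~\ref{main} there are $c,C>0$ such that:
\begin{enumerate}[\rm(i)]
\item \emph{(Anderson localization)} Almost surely, the spectrum of $H^{(N)}$ is pure point and every eigenfunction decays exponentially.
\item \emph{(Dynamical localization)} For $H=H^{(N)}$, and for $H=H_\La$ with $\La$ any $N$-particle box, we have for all $\x,\y$
\[
\E\sup_{t\in\R}\abs{\langle\delta_{\x},e^{-itH}\delta_{\y}\rangle}\le\E\,Q(\x,\y)\le Ce^{-c\,d_S(\x,\y)^\zeta}.
\]
\item \emph{(Decay of eigenfunction correlations)} Almost surely there is $C_\omega$ such that for all eigenvalues $E$ of $H^{(N)}$, all $\phi,\psi\in\Ran P_E$ and all $\x,\y$,
\[
\abs{\phi(\x)}\abs{\psi(\y)}\le C_\omega\langle\x\rangle^{Nd+1}\norm{T_{\x}^{-1}\phi}\,\norm{T_{\y}^{-1}\psi}\,e^{-c\,d_S(\x,\y)^\zeta}.
\]
\end{enumerate}
\end{corollary}

\section{Preliminaries}

Unless stated otherwise, $C$ denotes constants that depend only on $d,N,\alpha,\beta$ and on upper bounds for $\kappa$ and $A$. We call these data the \emph{parameters}.

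\subsection{Mobile particles and spectators}

\begin{definition}
A \emph{system of type $(n,k)$} is a pair $(\Omega,J)$, where $\Omega$ is an $n$-particle rectangle, $J\subset\{1,\dots,n\}$ has $k\ge1$ elements, and $\Omega_j$ is disjoint from $\Pi=\bigcup_{i\in J}\Omega_i$ for all $j\notin J$. The particles in $J$ are \emph{mobile}, and the others are \emph{spectators}.
\end{definition}

For a system we put
\[
\Omega_J=\prod_{i\in J}\Omega_i,\qquad\cK=\ell^2(\Omega_{J^c}),\qquad v=\dim\cK,
\]
with $\cK=\mathbb C$ if there are no spectators. Bold letters now denote points of $\Omega_J$, and
\[
B_r(\x)=\{\y\in\Omega_J:\norm{\y-\x}\le r\}.
\]
For $B\subset\Omega_J$ we write $H_B$ for $H_{B\times\Omega_{J^c}}$ and let it act on functions $B\to\cK$. Thus $G_B(E;\x,\y)$ is an operator on $\cK$, with adjoint $G_B(E;\y,\x)$. We often drop $E$.

The symbols $\P_J$ and $\E_J$ refer to the variables $\{\omega_u\}_{u\in\Pi}$. All other variables are frozen, and \emph{every estimate is uniform in their values}.

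For $B\subset B'\subset\Omega_J$, let $\partial B$ be the set of pairs of nearest neighbors $(\bu,\bu')\in B\times(B'\setminus B)$. The set $B'$ will be clear from the context, and $\abs{\partial B}\le2Nd\abs B$. We call $\psi\colon\Omega_J\to\cK$ a \emph{solution on $B$} if $(H_{\Omega_J}-E)\psi$ vanishes on $B$. When the resolvents exist, for $\x\in B$ we have
\begin{align}
\psi(\x)&=\sum_{(\bu,\bu')\in\partial B}G_B(\x,\bu)\psi(\bu')&&(\psi\text{ a solution on }B,\ B'=\Omega_J),\label{poisson}\\
G_{B'}(\x,\y)&=\sum_{(\bu,\bu')\in\partial B}G_B(\x,\bu)G_{B'}(\bu',\y)&&(\y\in B'\setminus B).\label{gre}
\end{align}

\begin{lemma}\label{inner}
Let $L\ge2$ be an integer. Let $\Omega$ be $\Z^{nd}$ or a rectangle with at least $L+1$ sites in each direction. Every $\x\in\Omega$ lies in a box $\bC(\x)\subset\Omega$ of side $L$ such that $\norm{\bu-\x}\ge L/3$ for all $(\bu,\bu')\in\partial\bC(\x)$, the boundary being taken in $\Omega$.
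\end{lemma}

\begin{proof}
In each direction take the interval from $\lfloor L/2\rfloor$ below the coordinate of $\x$ to $\lceil L/2\rceil$ above it. If it sticks out of $\Omega$, slide it back until it fits.
\end{proof}

\subsection{Wegner estimates}

The next lemma requires no monotonicity in the individual variables. Zeros of determinants have been used for non-monotone models before; see \cite{B,ESS}.

\begin{lemma}\label{abstract}
Let $\Gamma\subset\Z^d$ be finite and $T=T_0+\sum_{u\in\Gamma}\omega_uD_u$, where $T_0$ and $D_u$ are fixed Hermitian $M\times M$ matrices with $\norm{D_u}\le N$ and $\sum_uD_u\ge1$. Then for all $\eps>0$,
\[
\P\{\dist(0,\sigma(T))\le\eps\}\le10N\kappa\abs\Gamma M\eps^\alpha .
\]
\end{lemma}

\begin{proof}
Let $p(\omega)=\det(T-i\eps)$ and $D=\sum_uD_u$. Then
\[
X:=\sum_{u\in\Gamma}\im\frac{\partial_up}{p}=\im\tr\bigl((T-i\eps)^{-1}D\bigr)=\eps\tr\bigl((T^2+\eps^2)^{-1}D\bigr)\ge\eps\tr(T^2+\eps^2)^{-1}.
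\]
So $X\ge0$, and $X\ge1/(2\eps)$ on the event in question.

Fix all variables except $\omega_u$. Then $p$ is a nonzero polynomial in $\omega_u$ of degree at most $M$, and $\partial_up/p=\sum_z(\omega_u-z)^{-1}$, the sum running over its zeros. If $\omega_u$ is complex with $\abs{\im\omega_u}<\eps/N$, the imaginary part of $T-i\eps$ is negative definite. Hence every zero $z=x\pm iy$ has $y\ge\eps/N$. Cutting $\R$ into intervals of length $y$, starting from $x$, we get
\[
\int\frac{y\,d\mu(t)}{(t-x)^2+y^2}\le2\kappa y^{\alpha-1}\sum_{j\ge0}\frac1{1+j^2}\le5N\kappa\eps^{\alpha-1}.
\]
Thus $\E X\le5N\kappa\abs\Gamma M\eps^{\alpha-1}$, and Markov's inequality finishes the proof.
\end{proof}

Two rectangles $B,B'\subset\Omega_J$ are \emph{separated} if $B\cap\pi B'=\emptyset$ for every permutation $\pi$ of $J$.

\begin{theorem}\label{wegner}
Let $(\Omega,J)$ be a system, $E\in\R$ and $\eps>0$.
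\begin{enumerate}[\rm(i)]
\item For any $B\subset\Omega_J$,
\[
\P_J\{\dist(E,\sigma(H_B))\le\eps\}\le10N\kappa v\abs B^2\eps^\alpha .
\]
\item For separated rectangles $B,B'\subset\Omega_J$,
\[
\P_J\{\dist(\sigma(H_B),\sigma(H_{B'}))\le\eps\}\le10N^2\kappa v^2\abs B^2\abs{B'}\eps^\alpha .
\]
\item Let $\x,\y\in B$ have mobile particles at the sites $w$ and $w'$, respectively. For almost all values of the other variables in $\Pi$, the probability in $\omega_w,\omega_{w'}$ that $\norm{G_B(E;\x,\y)}\ge1/\eps$ is at most $20N\kappa v\abs B\eps^\alpha$.
\end{enumerate}
These bounds hold for an arbitrary real function in place of $U^{(n)}$.
\end{theorem}

\begin{proof}
Let $N_u$ be multiplication by the number of particles at $u$, so that the random potential is $\sum_u\omega_uN_u$. For (i), apply Lemma~\ref{abstract} to $H_B-E$, with $\Gamma$ the set of positions of one fixed mobile particle in $B$.

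For (ii), join $i\in J$ to $j\in J$ if $B_i\cap B'_j\ne\emptyset$. Separation means that this bipartite graph has no perfect matching. By Hall's marriage theorem, some $I\subset J$ has fewer than $\abs I$ neighbors. Let $\Gamma=\bigcup_{i\in I}B_i$. Every configuration in $B$ has at least $\abs I$ particles in $\Gamma$. Every configuration in $B'$ has at most $\abs I-1$, and no spectator is in $\Gamma$. So Lemma~\ref{abstract} applies to
\[
T=H_B\otimes1-1\otimes H_{B'},\qquad D_u=N_u\otimes1-1\otimes N_u,
\]
and $\sigma(T)=\sigma(H_B)-\sigma(H_{B'})$.

For (iii), let $\Gamma=\{w,w'\}$, and let $\chi$ project onto the configurations with a particle in $\Gamma$. The compression of $H_B-E$ to $\Ran(1-\chi)$ does not involve $\omega_w$ or $\omega_{w'}$, and it is almost surely invertible by (i). By the Schur complement formula, $\chi G_B(E)\chi$ is the inverse of an operator $T_0+\sum_{u\in\Gamma}\omega_uN_u$ on $\Ran\chi$. Now use Lemma~\ref{abstract}.
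\end{proof}

\subsection{From one energy to all energies}

The following argument is in the spirit of \cite{ETV,CS3}.

\begin{lemma}\label{convert}
Let $\La$ be a box of side $L$, let $0<t\le1$, and let $\Phi(E)$ be the maximum of $\abs{G_\La(E;\x,\y)}$ over $\norm{\x-\y}\ge L/100$. If $\P\{\Phi(E)>t\}\le p$ for every $E\in\R$, then
\[
\P\bigl\{\exists E:\ \dist(E,\sigma(H_\La))\ge t\text{ and }\Phi(E)>2t\bigr\}\le C_\mu\abs\La\,(t^\tau+pt^{-4}),
\]
where $C_\mu$ depends only on $d,N,\tau,\mu$.
\end{lemma}

\begin{proof}
Outside an event of probability $C_\mu\abs\La t^\tau$, all variables entering $H_\La$ satisfy $\abs{\omega_u}\le1/t$. Then $\sigma(H_\La)$ lies within $2Nd+N/t$ of the set $U^{(n)}(\La)$. If $\Phi(E)>2t$, then $E$ is within $1/t$ of the spectrum. Hence $[E-1,E+1]$ lies in a nonrandom set $\Sigma$ of measure at most $C\abs\La/t$. If also $\dist(E,\sigma(H_\La))\ge t$, the resolvent identity gives $\Phi(E')>t$ for $\abs{E'-E}\le t^3/2$. So the set $\{E'\in\Sigma:\Phi(E')>t\}$ has measure at least $t^3$, while its expected measure is at most $p\abs\Sigma$.
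\end{proof}

\subsection{Admissible systems}

Let $K\ge1$ and $L_1\le\dots\le L_N$ be integers, to be chosen later.

\begin{definition}
For a system of type $(n,k)$, a rectangle $B\subset\Omega_J$ is \emph{thick} if it has at least $L_k+1$ sites in each direction. Given $D_*\ge1$, the system is \emph{$D_*$-admissible} if $\Omega_J$ is thick and
\[
\dist(\Omega_j,\Pi)\ge2N\max\{D_*,\diam\Omega_j\}^K\quad\text{for all }j\notin J .
\]
\end{definition}

Admissibility is preserved if we decrease $D_*$, delete spectators, or replace $\Omega_J$ by a thick subrectangle. If $\Omega_J$ is thick, so is $B_\ell(\x)$ for $\ell\ge L_k$. The next two lemmas create and remove spectators.

\begin{lemma}\label{split}
Let $(\Omega,J)$ be $D_*$-admissible of type $(n,k)$, and let $\ell\ge\max\{L_k,D_*\}$ be an integer. Suppose $\x\in\Omega_J$ has $\diam\x\ge3N^2(2\ell)^K$, and put $B=B_\ell(\x)$. Then $J$ splits into nonempty sets $J_1,J_2$ such that both systems $(B\times\Omega_{J^c},J_i)$ are $D_*$-admissible.

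If $\y\in B$ and $\norm{\y-\x}=\ell$, then $\norm{\y_{J_i}-\x_{J_i}}=\ell$ for some $i$, and $G_B(\x,\y)$ is a block of the kernel of the $i$th system at $(\x_{J_i},\y_{J_i})$.
\end{lemma}

\begin{proof}
The graph on $J$ that joins particles of $\x$ closer than $3N(2\ell)^K$ is disconnected. Let $J_1$ be a component and $J_2=J\setminus J_1$. The factors of $B$ have diameter at most $2\ell$, and factors from different $J_i$ are at distance at least $3N(2\ell)^K-2\ell\ge2N(2\ell)^K$. The old spectators are no closer to the mobile particles than before. The last assertion is clear.
\end{proof}

\begin{lemma}\label{remove}
Let $(\Omega,J)$ be a $D_*$-admissible system with spectators, and put
\begin{equation}\label{defD}
D=\max\Bigl\{D_*,\max_{j\notin J}\diam\Omega_j\Bigr\},\qquad\delta=NdA\,D^{1-\beta K}.
\end{equation}
There is a nonempty $S\subset J^c$ such that for every rectangle $B\subset\Omega_J$ of diameter at most $D$,
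\[
H_B=H^0_B+W,\qquad H^0_B=H'_B\otimes1+1\otimes h,\qquad\norm W\le\delta .
\]
Here $H'$ belongs to the system with the particles in $S$ deleted, $h$ acts on $\ell^2(\Omega_S)$ and does not involve the variables in $\Pi$, and $W$ is a nonrandom multiplication operator. Also,
\begin{equation}\label{vD}
D/D_*\le v\le(D+1)^{(N-1)d}.
\end{equation}
\end{lemma}

\begin{proof}
Join two spectators $i,j$ if $\dist(\Omega_i,\Omega_j)\le D^K$. Let $S$ be the component of a spectator $j_0$ with the largest $\diam\Omega_{j_0}$. For $j\in S$, all points of $\Omega_j$ are within $(N-2)(D^K+D)$ of $\Omega_{j_0}$, while $\dist(\Omega_{j_0},\Pi)\ge2ND^K$. So the particles in $S$ stay at distance more than $D^K$ from all the others.

Any two points of $B\times\Omega_{J^c}$ are joined inside this set by a path of at most $NdD$ steps. By \eqref{cross}, $U_S$ differs there from a constant $c$ by at most $\delta$. Take $h=H_{\Omega_S}+c$ and $W=U_S-c$. The bounds \eqref{vD} are immediate.
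\end{proof}

\section{The multiscale analysis with spectators}\label{secmsa}

We fix the numbers
\[
Y=100\,N!,\quad P=\frac{256Nd}\alpha,\quad K_0=\Bigl\lceil\frac{4NdP+1}\beta\Bigr\rceil,\quad\gamma=K_0+3,\quad\theta_0=4P\gamma^3 .
\]
The starting condition for $k$ particles is a two-box estimate in the manner of \cite{DK}: for all $\ba,\bb\in\R^{kd}$ with $d_S(\ba,\bb)>L_k$,
\begin{equation}\label{start}
\P\bigl\{\exists E\in\R:\ \La^{(k)}_{L_k}(\ba)\text{ and }\La^{(k)}_{L_k}(\bb)\text{ are }(\theta_0,E)\text{-nonsuitable}\bigr\}\le L_k^{-\theta_0}.
\end{equation}

\begin{theorem}\label{criterion}
There are thresholds $\cL_k$, depending only on the parameters and on $L_1,\dots,L_{k-1}$, with the following property. If for $k=1,\dots,N$ condition \eqref{start} holds with an integer $L_k\ge\cL_k$, then all the conclusions of Theorem~\ref{main} hold.
\end{theorem}

We assume the hypotheses of this theorem in the next two subsections. They prove Propositions~\ref{propM} and~\ref{propF}, independently of each other. Both proofs are by induction on the type. We call $(n',k')$ \emph{earlier} than $(n,k)$ if $k'<k$, or if $k'=k$ and $n'<n$.

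\begin{induction}
The proposition being proved holds for all earlier types, with common constants that we mark with a prime. (For the type $(1,1)$ we set the primed constants equal to $1$.)
\end{induction}

``Large'' means larger than a number that depends only on the parameters and the primed constants. For the type $(k,k)$, the primed constants depend only on the parameters and on $L_1,\dots,L_{k-1}$. So we may assume that $L_k$ is large, and this defines $\cL_k$. We always take $D_*\ge D_*'$.

\subsection{The first multiscale analysis: arbitrary $\beta>0$}

In this subsection $K=K_0$. For a rectangle $B\subset\Omega_J$, let
\[
\eps_B(E)=\min\Bigl\{1,\ \min_{B'\subset B}\dist(E,\sigma(H_{B'}))\Bigr\},
\]
where $B'$ runs over rectangles.

\begin{proposition}\label{propM}
For each type there are $D_*,M,m>0$ and $\zeta\in(0,1]$ with the following property. Let $(\Omega,J)$ be a $D_*$-admissible system of that type, let $\x\in\Omega_J$, and let $L\ge M(1+\log v)$ be an integer. Then, with $\P_J$-probability at least $1-e^{-L^\zeta}$,
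\begin{equation}\label{eqM}
\norm{G_{B_L(\x)}(E;\x,\y)}\le e^{-mL}\,\eps_{B_L(\x)}(E)^{-2}
\end{equation}
for all $\y\in\Omega_J$ with $\norm{\y-\x}=L$ and all $E$ with $\eps_{B_L(\x)}(E)>0$.
\end{proposition}

Since \eqref{eqM} holds for all energies at once, we will not need a union bound over the states of the spectators. Goodness independent of the energy is also the point of view of \cite{EK,BM}.

We call $\z\in\Omega_J$ \emph{$(\ell,g,E)$-damped} if every solution $\psi$ on $B_\ell(\z)$ satisfies
\[
\norm{\psi(\z)}\le e^{-g}\max_{B_{\ell+1}(\z)}\norm\psi .
\]
We call $\z$ \emph{$(\ell,g,t)$-good} if it is $(\ell,g,E)$-damped whenever $\eps_{B_\ell(\z)}(E)\ge e^{-t}$. Goodness depends only on the variables that enter $H_{B_\ell(\z)}$.

A set is \emph{$(\ell,g,E)$-confining} if any two of its points that are not $(\ell,g,E)$-damped satisfy $d_S\le2\ell$. These points then lie within $2\ell$ of the permutations of one of them. Hence their distances to any fixed $\x$ lie in $N!$ intervals of length $4\ell$.

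We need the following deterministic lemma. Its second part is a radial descent argument of the kind found in \cite{CS4}.

\begin{lemma}\label{determ}
Let $L\ge Y\ell$ be integers, $g>0$, $\eps=\eps_{B_L(\x)}(E)>0$, and $\eta_L=2Nd(2L+1)^{Nd}$.
\begin{enumerate}[\rm(i)]
\item If $B_L(\x)$ is $(\ell,g,E)$-confining, every solution $\psi$ on $B_{L-1}(\x)$ satisfies
\[
\norm{\psi(\x)}\le\eta_L\,\eps^{-1}e^{-gL/(Y\ell)}\max_{B_L(\x)}\norm\psi .
\]
\item Let $L\ge\ell^2$ and $\bar g=g-\log(\eta_L/\eps)>0$. Suppose that at most $10L/\ell$ integers in $[1,L]$ are distances from $\x$ to a point that is not $(\ell,g,E)$-damped. Then $\x$ is $\bigl(L,(1-13/\ell)\bar gL/\ell,E\bigr)$-damped.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $r\in[1,L]$ bad if it is the distance from $\x$ to a point that is not damped.

(i) Let $w=\lceil L/(Y\ell)\rceil$. Then $2w(\ell+1)+1\le10L/Y$, so $[1,L-1]$ contains $5N!$ disjoint blocks of $2w(\ell+1)+1$ consecutive integers. An interval of length $4\ell$ meets at most three blocks. Hence some block, with center $\rho$, contains no bad integer. Starting from any $\z$ with $\norm{\z-\x}=\rho$, we can use damping $w$ times in succession, which gives $\norm{\psi(\z)}\le e^{-wg}\max_{B_L(\x)}\norm\psi$. Now apply \eqref{poisson} in $B_{\rho-1}(\x)$.

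(ii) Let $\psi$ be a solution on $B_L(\x)$, and $\Psi(r)=\max_{B_r(\x)}\norm\psi$. If $r+1\le L-\ell$ is not bad, then \eqref{poisson} in $B_r(\x)$, followed by damping, gives
\[
\Psi(r)\le e^{-\bar g}\,\Psi(r+\ell+2).
\]
If $r+1$ is bad, we use $\Psi(r)\le\Psi(r+1)$ instead. Starting from $r=0$, we stop at some $r\in[L-\ell,L+1]$. The number of steps of the first kind is at least
\[
\frac{L-\ell-10L/\ell}{\ell+2}\ge\Bigl(1-\frac{13}\ell\Bigr)\frac L\ell .\qedhere
\]
\end{proof}

Given an integer $\ell_0$ and $g_0>0$, put $t_0=g_0/16$ and, for $i\ge0$,
\[
\ell_{i+1}=\ell_i^\gamma,\qquad g_{i+1}=(1-2^{-i-2})\frac{\ell_{i+1}}{\ell_i}\,g_i,\qquad t_{i+1}=2^{-i-4}g_i,\qquad h_i=\log(v\ell_{i+2}).
\]
With $m_0=g_0/\ell_0$ we have $m_0/2\le g_i/\ell_i\le m_0$ and $t_i\le g_i$. Let $q_i$ be the supremum, over $\z\in\Omega_J$ and the frozen variables, of $\P_J\{\z\text{ is not }(\ell_i,g_i,t_i)\text{-good}\}$.

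\begin{lemma}\label{scales}
Let $(\Omega,J)$ be $D_*'$-admissible of type $(n,k)$. Suppose that $\ell_0\ge L_k$ is large and that
\begin{equation}\label{init}
\ell_0\ge2M'(1+\log v),\qquad Ph_1\le g_0\le m'\ell_0/4,\qquad q_0\le\ell_1^{-2Nd}.
\end{equation}
Then for all $i\ge0$,
\begin{equation}\label{qrec}
q_{i+1}\le e^{-\alpha t_i/2}+e^{-\ell_i^{\zeta'}/2}\le\ell_{i+2}^{-2Nd}.
\end{equation}
Moreover, let $\x\in\Omega_J$ and $Y\ell_i\le L\le Y\ell_{i+1}$. Outside an event of $\P_J$-probability at most $(3L)^{Nd}q_i+e^{-\alpha t_i/2}$, the bound \eqref{eqM} holds with $e^{-mL}$ replaced by $\eta_Le^{-m_0L/(2Y)}$.
\end{lemma}

\begin{proof}
We have $t_0=t_1\ge Ph_1/16$ and $h_i\le h_{i+1}\le\gamma h_i$. Since $\ell_0$ is large, $t_{i+1}\ge\gamma t_i$ for $i\ge1$. Therefore
\begin{equation}\label{th}
\alpha t_i\ge16Nd\,h_i\quad\text{for all }i\ge0 .
\end{equation}
This gives the second inequality in \eqref{qrec}. To prove the first, assume inductively that $q_i\le\ell_{i+1}^{-2Nd}$. Fix $\x$, write $\ell=\ell_i$, and let ``good'' mean $(\ell_i,g_i,t_i)$-good.

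\emph{Resonances.} Let $\cW_i$ be the event that any two separated rectangles in $B_{\ell_{i+2}}(\x)$ have spectra more than $2e^{-t_i}$ apart. By Theorem~\ref{wegner}(ii) and \eqref{th},
\[
\P_J(\cW_i^c)\le Cv^2(2\ell_{i+2}+1)^{7Nd}e^{-\alpha t_i}\le e^{8Ndh_i-\alpha t_i}\le e^{-\alpha t_i/2}.
\]
If a good point $\z$ is not $(\ell,g_i,E)$-damped, some rectangle in $B_\ell(\z)$ has spectrum within $e^{-t_i}$ of $E$. If $d_S(\z,\z')>2\ell$, then $B_\ell(\z)$ and $B_\ell(\z')$ are separated. So on $\cW_i$ the good points of $B_{Y\ell_{i+1}}(\x)$ form an $(\ell,g_i,E)$-confining set for every $E$.

\emph{Points with $\diam\z>\ell^{K+1}$.} Lemma~\ref{split} gives two systems of earlier type, with spectator dimension at most $v(2\ell+1)^{Nd}$. By \eqref{init}, the induction hypothesis applies to both at scale $\ell$. Their subrectangles are subrectangles of $B_\ell(\z)$. Hence, with probability at least $1-2e^{-\ell^{\zeta'}}$,
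\[
\norm{G_{B_\ell(\z)}(E;\z,\y)}\le e^{-m'\ell+2t_i}\quad\text{whenever }\norm{\y-\z}=\ell\text{ and }\eps_{B_\ell(\z)}(E)\ge e^{-t_i}.
\]
Since $2t_i+g_i\le3m'\ell/4$, it follows from \eqref{poisson} that $\z$ is then good.

\emph{Points with $\diam\z\le\ell^{K+1}$.} For such points at mutual distances greater than $4\ell^{K+1}$, goodness depends on disjoint sets of variables in $\Pi$. The probability that $B_{\ell_{i+1}}(\x)$ contains $\ell$ of them, none good, is at most $\bigl((2\ell_{i+1}+1)^{Nd}q_i\bigr)^\ell\le e^{-\ell}$.

Combining the three cases, outside an event of probability at most
\[
e^{-\alpha t_i/2}+2(2\ell_{i+1}+1)^{Nd}e^{-\ell^{\zeta'}}+e^{-\ell}\le e^{-\alpha t_i/2}+e^{-\ell^{\zeta'}/2},
\]
the event $\cW_i$ holds, and the points of $B_{\ell_{i+1}}(\x)$ that are not good lie in at most $\ell$ balls of radius $4\ell^{K+1}$. Then for every $E$ the number of bad distances is at most
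\[
\ell(8\ell^{K+1}+1)+N!\,(4\ell+1)\le10\ell^{K+2}=10\ell_{i+1}/\ell .
\]
If $\eps=\eps_{B_{\ell_{i+1}}(\x)}(E)\ge e^{-t_{i+1}}$, then \eqref{th} gives $\log(\eta_{\ell_{i+1}}/\eps)\le2t_{i+1}=2^{-i-3}g_i$. Also $13/\ell\le2^{-i-3}$. By Lemma~\ref{determ}(ii), $\x$ is $(\ell_{i+1},g_{i+1},t_{i+1})$-good. This proves \eqref{qrec}.

For the last assertion, suppose that $\cW_i$ holds and that all points of $B_L(\x)$ are good. Then $B_L(\x)$ is confining for every $E$. Apply Lemma~\ref{determ}(i) to $\psi=G_{B_L(\x)}(E;\cdot,\y)\varphi$, extended by zero, with $\varphi\in\cK$ a unit vector. This is a solution on $B_{L-1}(\x)$, bounded by $\eps_{B_L(\x)}(E)^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propM}]
We first note what Lemma~\ref{scales} gives when $m_0\ge c>0$. Since $2^i\le\log\ell_i$, we have $t_i\ge\ell_i^{1/(2\gamma)}$ once $\ell_i$ is large also in terms of $c$. For such $i$, \eqref{qrec} gives
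\[
q_{i+1}\le\exp\bigl(-\ell_{i+1}^{\zeta''}\bigr),\qquad\zeta''=\tfrac1{2\gamma}\min\{\zeta',\tfrac1{2\gamma}\}.
\]
So the conclusion of the proposition holds, with $m=c/(4Y)$ and $\zeta=\zeta''/(2\gamma)$, in two situations:
\begin{enumerate}[(1)]
\item for all $L$ above a threshold depending only on $\ell_0$, $c$, the parameters and the primed constants;
\item for all $L\ge Y\ell_0$, if $\ell_0$ is large also in terms of $c$ and $q_0\le\exp(-\ell_0^{\zeta'})$.
\end{enumerate}
It remains to verify \eqref{init}.

\emph{No spectators.} Here $v=1$. Take $\ell_0=YL_k$ and $g_0=\frac12\theta_0\log L_k$. The first two conditions in \eqref{init} hold because $L_k$ is large. Let $\bC(\z)$ be the boxes of side $L_k$ from Lemma~\ref{inner}. If $\bC(\z)$ is $(\theta_0,E)$-suitable, then by \eqref{poisson} $\z$ is $(L_k,g,E)$-damped with $g=(\theta_0-2Nd)\log L_k$. If $d_S(\z,\z')>2L_k$, the centers of $\bC(\z)$ and $\bC(\z')$ satisfy $d_S>L_k$.

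By \eqref{start}, $B_{\ell_0}(\x)$ is therefore $(L_k,g,E)$-confining for all $E$, outside an event of probability at most $(2\ell_0+1)^{2Nd}L_k^{-\theta_0}\le\ell_1^{-2Nd}$. Since $\eta_{\ell_0}e^{t_0-g}\le e^{-g_0}$, Lemma~\ref{determ}(i) shows that $\x$ is then $(\ell_0,g_0,t_0)$-good. We conclude by (1) with $c=m_0$, choosing $M$ accordingly.

\emph{Spectators present.} With $D$ and $\delta$ as in \eqref{defD}, take
\[
\ell_0=\lceil M_0\log D\rceil,\qquad g_0=2NdP\log D,\qquad M_0=8Nd\,(M'+P/m').
\]
Then $m_0\ge c:=NdP/M_0$, and $c$ does not depend on $D$. We choose $D_*\le D$ so large that $\ell_0$ is large also in terms of $c$, that $L_k\le\ell_0\le D/2$, and that the estimates below hold. By \eqref{vD}, $h_1\le2Nd\log D$, and the first two conditions in \eqref{init} follow. The choice of $K$ gives $\delta\le Ce^{-2g_0}$.

Apply Lemma~\ref{remove} to $B=B_{\ell_0}(\x)$. The system $H'$ is of earlier type, so it satisfies \eqref{eqM} at scale $\ell_0$ with probability at least $1-\exp(-\ell_0^{\zeta'})$. On this event, let $\eps=\eps_B(E)\ge e^{-t_0}$, so that $\eps\ge2\delta$. For every $\lambda\in\sigma(h)$ and every rectangle $B'\subset B$,
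\[
\dist(E-\lambda,\sigma(H'_{B'}))\ge\eps-\delta\ge\eps/2 .
\]
The resolvent $G_B^0(E)$ of $H^0_B$ is the direct sum of the operators $G'_B(E-\lambda)$, and $\norm{G_B-G_B^0}\le2\delta\eps^{-2}$. So for $\norm{\y-\x}=\ell_0$,
\[
\norm{G_B(E;\x,\y)}\le(4e^{-m'\ell_0}+2\delta)\,\eps^{-2}\le Ce^{-15g_0/8}\le e^{-g_0}/\eta_{\ell_0}.
\]
By \eqref{poisson}, $\x$ is $(\ell_0,g_0,t_0)$-good. Thus $q_0\le\exp(-\ell_0^{\zeta'})\le\ell_1^{-2Nd}$, and (2) applies. Finally, since $D\le D_*v$, we can choose $M$ so that $M(1+\log v)\ge Y\ell_0$.
\end{proof}

\subsection{The second multiscale analysis: exponential bounds}

In this subsection we assume \eqref{beta0} and take $K=1$ and $s=\alpha/4$.

\begin{proposition}\label{propF}
For each type there are $D_*,C_*,p,m>0$ such that, for every $D_*$-admissible system of that type, all $E\in\R$ and all $\x,\y\in\Omega_J$,
\[
\E_J\norm{G_{\Omega_J}(E;\x,\y)}^s\le C_*\abs\Omega^pe^{-m\norm{\x-\y}}.
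\]
\end{proposition}

Integrating the tail bound of Theorem~\ref{wegner}(i) gives
\begin{equation}\label{apriori}
\E_J\norm{G_B(E)}^{js}\le C(v\abs B^2)^{j/4},\qquad j=1,2,3 .
\end{equation}
Let $B\subset B'$, $\x\in B$ and $\y\in B'\setminus B$. We use \eqref{gre}, then the inequality $\E X^sZ^s\le(\E X^s)^{1/2}(\E X^sZ^{2s})^{1/2}$, and then \eqref{apriori}. This gives
\begin{equation}\label{onestep}
\E_J\norm{G_{B'}(\x,\y)}^s\le C(v\abs{B'})^2\max_{(\bu,\bu')\in\partial B}\bigl(\E_J\norm{G_B(\x,\bu)}^s\bigr)^{1/2}.
\end{equation}

Fix a $D_*$-admissible system of type $(n,k)$, and put $r_*=12N^2\max\{L_k,D_*'\}$. Below, constants with a numerical index, other than $M_0$ and $r_i$, depend only on the parameters and the primed constants.

\begin{lemma}\label{spread}
Let $B\subset\Omega_J$ be a thick rectangle and $r\ge r_*$. If $\x,\y\in B$ satisfy $\norm{\x-\y}\ge r$ and $\diam\x>r/2$, then
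\[
\E_J\norm{G_B(\x,\y)}^s\le C_1(v\abs B)^{p_1}e^{-m_1r}.
\]
\end{lemma}

\begin{proof}
Let $\ell=\lfloor r/(12N^2)\rfloor$, and apply \eqref{onestep} to $B\cap B_\ell(\x)\subset B$. By Lemma~\ref{split} and the induction hypothesis, each expectation on the right is at most $C_*'(v\abs B)^{p'}e^{-m'\ell}$.
\end{proof}

For $z\in\Z^d$ put $B[z,r]=\{\bu\in B:\norm{u_j-z}\le r\text{ for all }j\in J\}$. Let $f(r)$ be the supremum of $\E_J\norm{G_B(E;\x,\y)}^s$ over $E$, the frozen variables, thick rectangles $B\subset\Omega_J$, and points $\x,\y\in B$ such that for some $i\in J$
\begin{equation}\label{deff}
B=B[x_i,r],\qquad\max_j\norm{x_j-x_i}\le r/2,\qquad\max_j\norm{y_j-x_i}=r .
\end{equation}
The next lemma adapts the rescaling inequality of Aizenman and Warzel \cite{AW}.

\begin{lemma}\label{double}
For integers $r\ge r_*$, with $q=3Nd$ and some $C_2\ge1$,
\[
f(2r+2)\le C_2r^qv^{1/4}f(r)^2+C_2(rv)^{p_2}e^{-m_1r}.
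\]
\end{lemma}

\begin{proof}
Let $B,\x,\y,i$ satisfy \eqref{deff} with $2r+2$ in place of $r$. Choose $j$ with $\norm{y_j-x_i}=2r+2$. Then $\norm{\x-\y}>r$. If $\x$ or $\y$ has diameter greater than $r/2$, we use Lemma~\ref{spread}. Otherwise $B^1=B[x_i,r]$ and $B^2=B[y_j,r]$ are thick and contain $\x$ and $\y$, respectively.

If $(\bu,\bu')\in\partial B^1$, then $\bu'$ has a particle at a site $w$ with $\norm{w-x_i}=r+1$, and hence $\norm{w-y_j}>r$. In particular $\bu'\notin B^2$. Likewise, if $(\bw,\bw')\in\partial B^2$, then $\bw'$ has a particle at a site $w'$ farther than $r$ from both $x_i$ and $y_j$. Using \eqref{gre} twice,
\[
G_B(\x,\y)=\sum_{(\bu,\bu')\in\partial B^1}\ \sum_{(\bw,\bw')\in\partial B^2}G_{B^1}(\x,\bu)\,G_B(\bu',\bw')\,G_{B^2}(\bw,\y).
\]
The outer factors do not involve $\omega_w$ or $\omega_{w'}$. By Theorem~\ref{wegner}(iii), the average of $\norm{G_B(\bu',\bw')}^s$ over these variables is at most $C(v\abs B)^{1/4}$. The outer factors are independent under $\P_J$, and each has $s$th moment at most $f(r)$. Since $\abs B\le(4r+5)^{Nd}$, the lemma follows.
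\end{proof}

\begin{proof}[Proof of Proposition~\ref{propF}]
Given an integer $r_0\ge r_*$, put
\[
r_{i+1}=2r_i+2,\qquad\rho_i=r_i+2=2^i\rho_0,\qquad F_i=2^{q+1}C_2\rho_i^qv^{1/4}f(r_i).
\]
By Lemma~\ref{double} there is $M_1$ such that, if $\rho_0\ge M_1(1+\log v)$, then
\[
F_{i+1}\le\tfrac12F_i^2+\tfrac12e^{-m_1\rho_i/2}.
\]
Consequently, for $0<\nu\le m_1/4$,
\begin{equation}\label{iter}
F_0\le e^{-\nu\rho_0}\quad\Longrightarrow\quad f(r_i)\le F_i\le e^{-\nu\rho_i}\ \text{ for all }i .
\end{equation}
We now start this recursion, with $\nu$ independent of the system. Let $B,\x,\y$ satisfy \eqref{deff} with $r=r_0$.

\emph{No spectators.} Take $r_0=12N^2L_k$. Apply \eqref{start} to a box and a distant translate of it, which are independent and identically distributed. It follows that a box of side $L_k$ is $(\theta_0,E)$-nonsuitable with probability at most $L_k^{-\theta_0/2}$. Let $\bC(\x)\subset B$ be the box of side $L_k$ from Lemma~\ref{inner}; it does not contain $\y$. By \eqref{apriori} and the Cauchy--Schwarz inequality,
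\[
\E\abs{G_{\bC(\x)}(\x,\bu)}^s\le CL_k^{Nd-\theta_0s}\quad\text{for }(\bu,\bu')\in\partial\bC(\x).
\]
Then \eqref{onestep} gives $F_0\le CC_2L_k^{6Nd-\theta_0s/2}\le e^{-1}$. So \eqref{iter} applies with $\nu=\min\{1/\rho_0,m_1/4\}$.

\emph{Spectators present.} Take $r_0=\lceil M_0\log D\rceil$, with $D$ as in \eqref{defD}. We choose $M_0$ first. We then choose $D_*$ so large that $r_*\le r_0\le D/2$, which makes Lemma~\ref{remove} applicable to $B$. The resolvent $G_B^0(E)$ is a direct sum of at most $v$ operators $G'_B(E-\lambda)$, where $\lambda$ is not random under $\P_J$. The induction hypothesis gives
\[
\E_J\norm{G^0_B(\x,\y)}^s\le vC_*'(v\abs B)^{p'}e^{-m'r_0/2}.
\]
The bound \eqref{apriori} holds for $G_B^0$ as well. Hence
\[
\E_J\norm{G_B-G_B^0}^s\le\delta^s\,\E_J\bigl(\norm{G_B}\,\norm{G_B^0}\bigr)^s\le C\delta^sv^{1/2}\abs B,
\]
and therefore
\[
F_0\le C_3r_0^{p_3}\bigl(v^{p'+2}e^{-m'r_0/2}+\delta^sv^{3/4}\bigr).
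\]
By \eqref{vD}, $\delta^sv^{3/4}\le CD^{-2\xi}$, where $8\xi=\alpha(\beta-1)-3(N-1)d$ is positive by \eqref{beta0}. Choose $M_0$ so that $v^{p'+2}e^{-m'r_0/2}\le D^{-2\xi}$ and $\rho_0\ge M_1(1+\log v)$. For $D_*$ sufficiently large we then have $F_0\le D^{-\xi}$ and $\rho_0\le2M_0\log D$. So \eqref{iter} applies with $\nu=\min\{\xi/(2M_0),m_1/4\}$.

\emph{Conclusion.} Let $\x,\y\in\Omega_J$. If $\norm{\x-\y}<2r_0$, the claim follows from \eqref{apriori}, because $e^{r_0}$ is bounded by a constant times a fixed power of $v$. Otherwise choose $r=r_i$ with $2r_i\le\norm{\x-\y}<2r_{i+1}$, so that $r\ge\norm{\x-\y}/5$. If $\diam\x>r/2$, use Lemma~\ref{spread}. If not, fix $j\in J$ and apply \eqref{onestep} to the thick rectangle $\Omega_J[x_j,r]$, which does not contain $\y$. The expectations on the right are at most $f(r)\le e^{-\nu r}$.
\end{proof}

\subsection{Completing the proof of the main theorem}

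\begin{proof}[Proof of Theorem~\ref{criterion}]
Let $\La$ be an $n$-particle box of sufficiently large side $L$, regarded as a system without spectators. We claim that there are $\bar m,c,c'>0$ and $\zeta\in(0,1]$, with $\zeta=1$ under \eqref{beta0}, such that with probability at least $1-e^{-c'L^\zeta}$
\begin{equation}\label{final}
\La\text{ is }(\bar m,E)\text{-regular for all }E\text{ with }\eps_\La(E)\ge e^{-cL^\zeta}.
\end{equation}

For arbitrary $\beta$, apply Proposition~\ref{propM} with $\zeta\le1/2$, at all points of $\La$ and all integer scales in $[L/200,L]$. If $\norm{\x-\y}\ge L/100$, then \eqref{gre} with $B=B_\ell(\x)$ and $\ell=\norm{\x-\y}-1$ gives
\[
\abs{G_\La(E;\x,\y)}\le C\abs\La e^{-m\ell}\eps_\La(E)^{-3}.
\]
This proves the claim with $\bar m=m/2$ and $c=1$.

Under \eqref{beta0}, use Proposition~\ref{propF} instead, and put $c=m/1000$ and $t=e^{-cL}$. By Markov's inequality, the function $\Phi$ of Lemma~\ref{convert} satisfies
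\[
\P\{\Phi(E)>t\}\le C_*\abs\La^{p+2}t^{-1}e^{-mL/100}=C_*\abs\La^{p+2}t^9 .
\]
That lemma gives the claim with $\zeta=1$ and $\bar m=c/2$.

A box has at most $(L+1)^{2Nd}$ subrectangles. So conclusion (i) of Theorem~\ref{main} follows from \eqref{final} and Theorem~\ref{wegner}(i). If $d_S(\ba,\bb)>L$, every subrectangle of $\La_L^{(n)}(\ba)$ is separated from every subrectangle of $\La_L^{(n)}(\bb)$. By Theorem~\ref{wegner}(ii), outside an event of probability $CL^{7Nd}e^{-\alpha cL^\zeta}$, for every $E$ one of the two boxes has $\eps_\La(E)\ge e^{-cL^\zeta}$. Together with \eqref{final} this gives conclusion (ii). Finally, we take $m$ small enough to serve both as the mass and in the probability bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We verify \eqref{start} in each case. Put
\[
\theta_1=\frac{\theta_0+4Nd}{\min\{\alpha,\tau\}},\qquad t=L^{-\theta_1},
\]
and take $\theta\ge4\theta_1+\theta_0+2Nd$. By Theorem~\ref{wegner}(ii), two separated boxes of side $L$ have spectra within $2t$ of each other with probability at most $CL^{-\theta_0-Nd}$. So \eqref{start} holds at a sufficiently large scale $L_k=L$ if every $k$-particle box $\La$ of side $L$ satisfies
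\begin{equation}\label{suff}
\P\{\exists E:\ \dist(E,\sigma(H_\La))\ge t\text{ and }\La\text{ is }(\theta_0,E)\text{-nonsuitable}\}\le\tfrac13L^{-\theta_0}.
\end{equation}

(a) For each $k$, \eqref{crit} allows us to use Lemma~\ref{convert} with $p=L^{-\theta}$ at arbitrarily large scales. This gives \eqref{suff}. We choose $L_1,\dots,L_N$ successively among these scales.

(b) Choose the scales $L_k=\lceil\cL_k\rceil$ successively, using the upper bound $\kappa\le1$. If two boxes of side $L_k$ are $(\theta_0,E)$-nonsuitable, their spectra are within $2L_k^{\theta_0}$ of each other. By Theorem~\ref{wegner}(ii) this has probability at most $C\kappa L_k^{3Nd+\theta_0}$. So \eqref{start} holds for all $k$ if $\kappa$ is small enough.

(c) For one particle there is no interaction, so case (a) applies with $N=1$ and $\beta=2$, after increasing $\theta$ if necessary. The proof of Corollary~\ref{cor} uses only the conclusions of the theorem. Hence the one-particle correlators satisfy $\E Q(x,y)\le Ce^{-c\norm{x-y}}$ in all boxes, with constants that now depend on $\mu$.

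Let $\La$ be a $k$-particle box of side $L$. By \eqref{cross} and induction on $k$, the function $U^{(k)}$ differs on $\La$ from a constant by at most $\delta=N^2dAL$. Let $H^0_\La$ be $H_\La$ with $U^{(k)}$ replaced by that constant. Expanding in products of one-particle eigenprojections gives
\[
\abs{G^0_\La(E;\x,\y)}\le\dist(E,\sigma(H^0_\La))^{-1}\prod_jQ(x_j,y_j).
\]
For large $L$, with probability at least $1-e^{-c'L}$, the product is at most $e^{-c'L}$ for all pairs with $\norm{\x-\y}\ge L/100$. On this event, if $\dist(E,\sigma(H_\La))\ge t\ge2\delta$, then for these pairs
\[
\abs{G_\La(E;\x,\y)}\le2t^{-1}e^{-c'L}+2\delta t^{-2}.
\]
Choose the scales $L_k$ successively and sufficiently large, using the upper bound $A\le1$. Then \eqref{suff} holds at all of them if $A$ is small enough.
\end{proof}

\section{Localization}\label{secloc}

We derive Corollary~\ref{cor} from Theorem~\ref{main}(ii), along the lines of \cite{DK,GK1,GK2,CS3}. Constants may now depend on $m$, $\zeta$ and $L_*$.

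\subsection{Anderson localization}

\begin{proof}[Proof of Corollary~\ref{cor}(i)]
For a discrete Schr\"odinger operator, spectrally almost every $E$ admits a nonzero polynomially bounded solution of $H\psi=E\psi$ (see \cite[Section~7]{Ki}). It therefore suffices to show that almost surely all such solutions decay exponentially.

Fix $\x$ and put $L(\y)=d_S(\x,\y)-1$, which differs from $\norm\y$ by at most $\norm\x+1$. By the Borel--Cantelli lemma, the following holds almost surely for every $\x$ and all but finitely many $\y$: for each $E$, one of the boxes $\La^{(N)}_{L(\y)}(\x)$ and $\La^{(N)}_{L(\y)}(\y)$ is $(m,E)$-regular.

Let $\psi$ be a solution as above, and choose $\x$ with $\psi(\x)\ne0$. If $\La^{(N)}_L(\z)$ is $(m,E)$-regular, with $\z\in\Z^{Nd}$ and $L$ large, then \eqref{poisson} gives
\[
\abs{\psi(\z)}\le CL^{Nd}e^{-mL/3}\max_{\norm{\bu-\z}\le L}\abs{\psi(\bu)}.
\]
Taking $\z=\x$ shows that $\La^{(N)}_L(\x)$ is nonregular for all large $L$. Taking $\z=\y$ then gives $\abs{\psi(\y)}\le e^{-m\norm\y/4}$ for all large $\norm\y$.
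\end{proof}

\subsection{Dynamical localization and eigenfunction correlations}

\begin{proof}[Proof of Corollary~\ref{cor}(ii) and (iii)]
The first inequality in (ii) follows from the spectral theorem. For the second we may assume that $L=\lfloor d_S(\x,\y)/3\rfloor$ is large, since $Q\le1$. Lemma~\ref{inner} gives boxes $\bC(\x)$ and $\bC(\y)$ of side $L$, inside $\Z^{Nd}$ or $\La$, whose centers satisfy $d_S>L$. With probability at least $1-e^{-mL^\zeta}$, one of them is $(m,E)$-regular for each $E$. Call this event $\mathcal R$.

If $\bC(\x)$ is $(m,E)$-regular, then every $\psi\in\Ran P_E$ satisfies
\begin{equation}\label{ef}
\abs{\psi(\x)}\le e^{-mL/3}\sum_{(\bu,\bu')\in\partial\bC(\x)}\abs{\psi(\bu')}.
\end{equation}
Taking the supremum over unit vectors, we get the same inequality with $\norm{P_E\delta_{\z}}$ in place of each $\abs{\psi(\z)}$. Summing over $E$, on $\mathcal R$ we obtain
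\[
Q(\x,\y)\le e^{-mL/3}\Bigl(\sum_{\partial\bC(\x)}Q(\bu',\y)+\sum_{\partial\bC(\y)}Q(\x,\bu')\Bigr)\le CL^{Nd}e^{-mL/3}.
\]
Off $\mathcal R$ we use $Q\le1$. This proves (ii).

For (iii), let
\[
W_{\x}(E)=\sup\bigl\{\abs{\psi(\x)}/\norm{T_{\x}^{-1}\psi}:0\ne\psi\in\Ran P_E\bigr\}\le1 .
\]
By \eqref{ef}, on $\mathcal R$ we have $\sup_EW_{\x}(E)W_{\y}(E)\le CL^{2Nd}e^{-mL/3}$. So, for $c$ small enough, this supremum is dominated by a random variable $Z_{\x,\y}$ with $\E Z_{\x,\y}\le Ce^{-2c\,d_S(\x,\y)^\zeta}$. Since $\sum_{\y}e^{-c\,d_S(\x,\y)^\zeta}$ is bounded uniformly in $\x$, the sum
\[
C_\omega=\sum_{\x,\y}\langle\x\rangle^{-Nd-1}e^{c\,d_S(\x,\y)^\zeta}Z_{\x,\y}
\]
has finite expectation. This proves (iii).
\end{proof}

\begin{thebibliography}{ETV}

\bibitem[AW]{AW} Aizenman, M., Warzel, S.: Localization bounds for multiparticle systems. Commun. Math. Phys. \textbf{290}, 903--934 (2009)

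\bibitem[B]{B} Bourgain, J.: An approach to Wegner's estimate using subharmonicity. J. Stat. Phys. \textbf{134}, 969--978 (2009)

\bibitem[BM]{BM} Bringmann, B., Mendelson, D.: An eigensystem approach to Anderson localization for multi-particle systems. arXiv:2010.03669

\bibitem[C1]{C1} Chulaevsky, V.: Efficient localization bounds in a continuous multi-particle Anderson model with long-range interaction. arXiv:1407.4671

\bibitem[C2]{C2} Chulaevsky, V.: Comprehensive proofs of localization in Anderson models with interaction. I. Two-particle localization estimates. arXiv:1410.1079

\bibitem[CS1]{CS1} Chulaevsky, V., Suhov, Y.: Eigenfunctions in a two-particle Anderson tight binding model. Commun. Math. Phys. \textbf{289}, 701--723 (2009)

\bibitem[CS2]{CS2} Chulaevsky, V., Suhov, Y.: Multi-particle Anderson localisation: induction on the number of particles. Math. Phys. Anal. Geom. \textbf{12}, 117--139 (2009)

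\bibitem[CS3]{CS3} Chulaevsky, V., Suhov, Y.: Efficient Anderson localization bounds for large multi-particle systems. arXiv:1404.3978

\bibitem[CS4]{CS4} Chulaevsky, V., Suhov, Y.: Multi-scale Analysis for Random Quantum Systems with Interaction. Progress in Mathematical Physics, Birkh\"auser (2014)

\bibitem[DK]{DK} von Dreifus, H., Klein, A.: A new proof of localization in the Anderson tight binding model. Commun. Math. Phys. \textbf{124}, 285--299 (1989)

\bibitem[EK]{EK} Elgart, A., Klein, A.: An eigensystem approach to Anderson localization. J. Funct. Anal. \textbf{271}, 3465--3512 (2016)

\bibitem[ESS]{ESS} Elgart, A., Shamis, M., Sodin, S.: Localisation for non-monotone Schr\"odinger operators. J. Eur. Math. Soc. \textbf{16}, 909--924 (2014)

\bibitem[ETV]{ETV} Elgart, A., Tautenhahn, M., Veseli\'c, I.: Localization via fractional moments for models on $\Z$ with single-site potentials of finite support. J. Phys. A \textbf{43}, 474021 (2010)

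\bibitem[FW]{FW} Fauser, M., Warzel, S.: Multiparticle localization for disordered systems on continuous space via the fractional moment method. Rev. Math. Phys. \textbf{27}, 1550010 (2015)

\bibitem[GK1]{GK1} Germinet, F., Klein, A.: Bootstrap multiscale analysis and localization in random media. Commun. Math. Phys. \textbf{222}, 415--448 (2001)

\bibitem[GK2]{GK2} Germinet, F., Klein, A.: New characterizations of the region of complete localization for random Schr\"odinger operators. J. Stat. Phys. \textbf{122}, 73--94 (2006)

\bibitem[Ki]{Ki} Kirsch, W.: An invitation to random Schr\"odinger operators. Panoramas et Synth\`eses \textbf{25}, Soc. Math. France, Paris, 1--119 (2008)

\bibitem[KN]{KN} Klein, A., Nguyen, S.T.: The bootstrap multiscale analysis for the multi-particle Anderson model. J. Stat. Phys. \textbf{151}, 938--973 (2013); arXiv:1212.5638

\end{thebibliography}
\end{document}
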